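\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Par}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\Lin}{\mathcal L}
\newcommand{\Rec}{\mathcal T}
\newcommand{\Dev}{\mathcal D}
\newcommand{\Tr}{\mathsf T}
\newcommand{\mg}{\mathsf m}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfM}{\mathbf M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Replica symmetry up to the de Almeida--Thouless line on cubic graphs and in the Viana--Bray model}
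\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the replica-symmetric phase of the Ising spin glass on the random cubic graph in an arbitrary external field, uniform or random. At every temperature, the replica-symmetric formula for the free energy is correct if and only if the de Almeida--Thouless condition holds. In a centered Gaussian field, we prove the same for the Viana--Bray model of every mean degree and for random regular graphs of every even degree. The proof combines a convexity property of the broadcast recursion on the tree with a continuity argument along the Franz--Leone interpolation.
\end{abstract}

\section{Introduction}

Spin glasses on sparse random graphs are the mean-field models in which each spin has finitely many neighbors. Let $D$ be a nonnegative integer random variable with $\Pp(D\ge3)>0$ and $\E e^{cD}<\infty$ for all $c$, and set
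\[
G(z)=\E z^D,\qquad d=G'(1),\qquad \kappa=G''(1)/d.
\]
Give each of $N$ vertices an independent copy of $D$ as its number of half-edges, and pair the half-edges uniformly at random, omitting one if their number is odd. On the resulting graph, define
\[
H_N(\sigma)=\beta\sum_{\text{edges }ij}J_{ij}\sigma_i\sigma_j+\sum_{i=1}^Nh_i\sigma_i,
\qquad
F_N=\frac1N\E\Big[\log\sum_{\sigma\in\{-1,1\}^N}e^{H_N(\sigma)}\Big].
\]
The couplings are independent copies of a bounded symmetric random variable $J\not\equiv0$. The fields are independent copies of an integrable random variable $h$, which may be constant. The case $D=3$ is the spin glass on the random cubic graph, the simplest Bethe lattice \cite{MP}. When $D$ is Poisson, $F_N$ agrees up to $o(1)$ with the free energy of the Viana--Bray model \cite{VB} on the Erd\H{o}s--R\'enyi graph. Multiplying the fields by independent random signs does not change $F_N$, so we take $h$ symmetric. A uniform field then becomes a field $\pm h$.

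Write $\theta=\tanh(\beta J)$ and $x\oplus y=(x+y)/(1+xy)$. A spin whose neighbors have cavity magnetizations $\mathbf x=(x_1,\dots,x_n)$ has partition function and magnetization
\[
Z(\mathbf x)=\sum_{\epsilon=\pm1}\frac{1+\epsilon\tanh h}2\prod_{i=1}^n(1+\epsilon\theta_ix_i),
\qquad
\mg(\mathbf x)=\tanh h\oplus\theta_1x_1\oplus\dots\oplus\theta_nx_n,
\]
where the $\theta_i$ are independent copies of $\theta$. For a symmetric probability measure $\mu$ on $[-1,1]$ and independent $m_i$ with law $\mu$, the replica-symmetric functional is
\begin{equation}\label{e:P}
\Par(\mu)=c_0+\E\log Z(m_1,\dots,m_D)-\frac d2\,\E\log(1+\theta m_1m_2),
\end{equation}
with $c_0=\E\log(2\cosh h)+\frac d2\E\log\cosh(\beta J)$. The replica-symmetric prediction for the free energy is $\Phi_{\mathrm{RS}}=\min_\mu\Par(\mu)$.

For $j=1,2$, let $D_j$ have generating function $G^{(j)}(z)/G^{(j)}(1)$. Thus $D_j=D-j$ on a regular graph. Let $T\mu$ be the law of $\mg(m_1,\dots,m_{D_1})$. Every minimizer $\nu$ of $\Par$ solves the cavity equation $T\nu=\nu$. For any solution $\nu$, we define $\alpha(\nu)$ to be the spectral radius of the operator
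\begin{equation}\label{e:K}
(\K\psi)(x)=\kappa\,\E\bigg[\frac{\theta^2(1-m^2)^2}{(1+\theta mx)^4}\,\psi(m\oplus\theta x)\bigg],
\qquad m=\mg(m_1,\dots,m_{D_2}),\quad m_i\sim\nu,
\end{equation}
on $C([-1,1])$. This is the growth rate of the spin-glass susceptibility on the tree, and it is the sparse counterpart of the parameter $\beta^2\E[\sech^4(\beta\sqrt qZ+h)]$ of de Almeida and Thouless \cite{AT}. The physical prediction is that replica symmetry holds exactly when $\alpha\le1$; see \cite{Thouless,PPR,JKK}.

For the Sherrington--Kirkpatrick model, Toninelli \cite{Toninelli} proved that the de Almeida--Thouless condition is necessary. Its sufficiency was shown by Chen \cite{Chen} for a centered Gaussian field and by Lopatto \cite{L1} for a uniform field. Sufficiency is not a formal matter, since it fails for some mixed $p$-spin models \cite{MS}.

On sparse graphs, interpolation gives upper bounds on the free energy \cite{FL,FLT,PT,LO}. In zero field, the replica-symmetric phase of the Viana--Bray model was studied in \cite{GT,CEJKK} by methods that rely on all the magnetizations being zero. With a field, the formula is known at sufficiently high temperature or low connectivity \cite{BCS}. It also follows from non-reconstruction on the random graph \cite{CPS}, a hypothesis on the unknown Gibbs measure. The full M\'ezard--Parisi formula for Poisson degrees has recently been established \cite{OAI,PanMP}, but it does not say when the infimum is replica symmetric. On trees, the analogous question is whether the Kesten--Stigum bound for reconstruction is tight. It is tight for nearly symmetric binary channels \cite{BCMR}, but not for strongly biased ones \cite{Mossel}, and a field does bias the spins.

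Our main result confirms the prediction for two families of models, with no assumption of large degree, high temperature, or weak field.

\begin{theorem}\label{t:main}
Assume one of the following conditions.
\begin{enumerate}
\item[\textup{(A)}] $D\le3$ almost surely.
\item[\textup{(B)}] $G''$ is convex on $[-1,1]$, and $\E\cos(kh)\ge0$ for all $k\in\R$.
\end{enumerate}
Then for every $\beta>0$, the functional $\Par$ has a unique minimizer $\nu$, and
\[
\lim_{N\to\infty}F_N=\Phi_{\mathrm{RS}}\quad\text{if }\alpha(\nu)\le1,
\qquad\qquad
\limsup_{N\to\infty}F_N<\Phi_{\mathrm{RS}}\quad\text{if }\alpha(\nu)>1.
\]
\end{theorem}

Condition (A) covers the cubic graph in any field, including a uniform one. Condition (B) covers Poisson degrees of every mean and regular graphs of every even degree, with centered Gaussian or Laplace fields, for example. We do not settle the case of a uniform field when degrees exceed three, or the case of odd regular degrees above three. Theorem~\ref{t:main} is proved in Section~\ref{s:conclusion}, and the argument is outlined in Section~\ref{s:overview}.

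We also show, in the appendix, that the field drives a transition at every temperature below the zero-field critical temperature, and at no other.

\begin{proposition}\label{p:phases}
Assume \textup{(A)} or \textup{(B)}, suppose that $\Pp(h=0)=0$, and consider the field $\lambda h$ with $\lambda\ge0$. If $\kappa\E\theta^2\le1$, then $F_N\to\Phi_{\mathrm{RS}}$ for every $\lambda$. If $\kappa\E\theta^2>1$, then this fails for all sufficiently small $\lambda$ and holds for all sufficiently large $\lambda$.
\end{proposition}

\section{Preliminaries}

From now on we subtract $c_0$ from $\Par$ and $F_N$. This amounts to giving vertices the weights $(1+\sigma_i\tanh h_i)/2$ and edges the weights $1+\theta\sigma_i\sigma_j$. We write $\mu[g]=\int g\,d\mu$. Constants $C$ depend on the model and may change from line to line.

\subsection{The replica-symmetric functional}

Sums over $n$ run over the even integers $n\ge2$. Put
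\[
c_n=d\,\E\theta^n>0,\qquad q_n(\mu)=\mu[x^n],\qquad (\mu,\mu')=\sum_n\frac{c_n}n\,q_n(\mu)q_n(\mu').
\]
The $c_n$ decay exponentially. Let $\hat\mu$ be the law of $\theta m$ for $m\sim\mu$. Let $\Psi(\eta)$ be the expectation of $\log Z(m_1,\dots,m_D)$ when the products $\theta_im_i$ are replaced by independent samples from $\eta$. Expanding the logarithm in \eqref{e:P} gives $\Par(\mu)=\Psi(\hat\mu)+\frac12(\mu,\mu)$. One more neighbor with magnetization $x$ multiplies $Z$ by $1+\theta x\mg$. Hence, along a segment $\mu^r=\mu+r\rho$,
\begin{equation}\label{e:dP}
\frac d{dr}\Par(\mu^r)=(\rho,\mu^r-T\mu^r).
\end{equation}
A minimizer exists by compactness. Taking $\rho=T\mu-\mu$ shows that it is a fixed point of $T$.

\begin{proposition}\label{p:unique}
Under \textup{(A)} or \textup{(B)}, the minimizer of $\Par$ is unique.
\end{proposition}

\begin{proof}
Let $\mu^r$, $0\le r\le1$, be the segment joining two minimizers, and set $p(r)=\Par(\mu^r)$. We claim that $p''$ is concave. Under (A), $p$ has degree at most three. Under (B), let $\chi_r(k)=\E\cos(k\artanh(\theta m))$ for $m\sim\mu^r$, which is affine in $r$. The identity
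$\log\cosh x=\int_0^\infty\frac{1-\cos kx}{k\sinh(\pi k/2)}\,dk$ gives
\[
p''(r)=\mathrm{const}-\int_0^\infty\E[\cos kh]\,\big(\chi_1(k)-\chi_0(k)\big)^2G''\big(\chi_r(k)\big)\frac{dk}{k\sinh(\pi k/2)},
\]
which proves the claim.

By \eqref{e:dP}, $p'(0)=p'(1)=0$, and minimality gives $p''(0),p''(1)\ge0$. Therefore $p$ is constant and every $\mu^r$ is a fixed point. The characteristic function of $\artanh m$ under $\mu^r$ is then affine in $r$ and equal to $\E[\cos kh]\,G'(\chi_r(k))/d$. Since $G'$ is strictly convex on $(0,1]$, we get $\chi_0=\chi_1$ near $k=0$, and everywhere by analyticity. So $\hat\mu^0=\hat\mu^1$, and $\mu^0=T\mu^0=T\mu^1=\mu^1$.
\end{proof}

For the rest of the paper, except in the appendix, $\nu$ denotes a minimizer. We abbreviate $\alpha=\alpha(\nu)$ and $q_n=q_n(\nu)$.

\begin{proposition}\label{p:isolated}
For every $t_1<1$, there is a weak neighborhood of $\nu$ in which, for all $t\le t_1$, the only solution of $\mu=T((1-t)\nu+t\mu)$ is $\nu$.
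\end{proposition}

\begin{proof}
Let $\mu$ be a solution, $\rho=\mu-\nu$, and $\mu^r=\nu+r\rho$. Let $g_{nj}(m)$ be the $j$th Taylor coefficient of $a\mapsto(m\oplus a)^n$. This function is bounded by $1$ on the unit disc, so $|g_{nj}|\le1$. We have
\[
b_r:=\frac d{dr}(\rho,T\mu^r)=\frac\kappa d\sum_{n,j}\frac{c_nc_j}n\,\E[g_{nj}(m)]\,q_n(\rho)q_j(\rho),
\]
where $j\ge2$ is even and $m=\mg(m_1,\dots,m_{D_2})$ with $m_i\sim\mu^r$. By Cauchy--Schwarz and dominated convergence, $\sup_r|b_r-b_0|\le o(1)(\rho,\rho)$ as $\mu\to\nu$. Minimality and \eqref{e:dP} give $b_0\le(\rho,\rho)$. Consequently,
\[
(\rho,\rho)=(\rho,T\mu^t-T\nu)=\int_0^tb_r\,dr\le(t_1+o(1))(\rho,\rho).
\]
For $\mu$ near $\nu$ this forces $(\rho,\rho)=0$. Both measures are symmetric, so $\mu=\nu$.
\end{proof}

We will use the one-step replica symmetry breaking bound. It is \cite[Theorem 3]{PT} for Poisson degrees and is proved in \cite{FLT,LO} for general degrees. It also follows from the interpolation of Section~\ref{s:interp} by inserting Poisson--Dirichlet weights as in \cite[Section 4]{PT}.

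\begin{theorem}\label{t:1rsb}
Let $(m_i,M_i)$ be independent, identically distributed pairs in $(-1,1)^2$. Let $\E'$ denote integration over the $M_i$ given all other variables. For $x\in(0,1)$,
\[
\limsup_{N\to\infty}F_N\le\frac1x\E\log\E'\big[Z(M_1,\dots,M_D)^x\big]-\frac d{2x}\E\log\E'\big[(1+\theta M_1M_2)^x\big].
\]
\end{theorem}

\subsection{Trees}

For $t\in[0,1]$, define a random tree $\Tr$ of depth $L$ with root $o$. Each vertex of depth less than $L$, called interior, has an independent field and an independent number $D_1$ of slots. With probability $t$, a slot holds an edge to a child, with weight $1+\theta\sigma\sigma'$. Otherwise it holds a \emph{factor} $1+a\sigma$, with $a\sim\hat\nu$. Let $\partial$ be the set of vertices at depth $L$, and let $|\Tr|$ be the number of edges and factors. Then $\E C^{|\Tr|}<\infty$ for every $C$.

Let $W(\sigma_\partial)$ be the partition function of the interior spins given the boundary spins, and let $A(\sigma_\partial)$ be the same sum with $\sigma_o$ inserted. Extend both to multi-affine functions on $[-1,1]^\partial$, and put $\varphi=A/W$. This is the root magnetization as a function of the boundary magnetizations. If $\bfm=(m_v)_{v\in\partial}$ has independent entries with law $\nu$, then $\varphi(\bfm)$ has law $\nu$. The chain rule gives
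\begin{equation}\label{e:chain}
\E\sum_{v\in\partial}\big(\partial_v\varphi(\bfm)\big)^2\Big|_{m_v=x}=t^L(\K^L1)(x).
\end{equation}
Given $\Tr$ and $\bfm$, sample $\tau\in\{-1,1\}^\partial$ with probability $\frac{W(\tau)}{W(\bfm)}\prod_v\frac{1+m_v\tau_v}2$, and set
\[
r_L(t)=\E\big[(\varphi(\tau)-\varphi(\bfm))^2\big].
\]
\emph{Non-reconstruction} is the statement that $r_L(t)\to0$ as $L\to\infty$.

\subsection{Proof overview for Theorem~\ref{t:main}}\label{s:overview}

We first show that $t\alpha<1$ implies non-reconstruction. The law of $(\varphi(\bfm),\varphi(\tau))$ converges to a fixed point of a nonlinear recursion, and we consider the segment joining it to the trivial fixed point. The linearization is stable at the trivial end by hypothesis, and at the other end because the iteration converges there. All linearizations along the segment are symmetric for one positive semidefinite form, and the resulting quadratic form is convex along the segment. Under (A) it is affine, and under (B) convexity comes from a Fourier representation. The two fixed points must therefore coincide. Convexity between two stable endpoints also underlies Lopatto's exclusion of gaps in the Parisi measure \cite{L2}, where it is obtained in a quite different way.

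We then interpolate between independent spins at $t=0$ and the original model at $t=1$. Suppose the replica-symmetric formula is correct up to a time $t_0<1$. Convexity of the free energy shows that, just after $t_0$, the multi-overlaps are close to the $q_n$ on average. Non-reconstruction and a small perturbation of the Hamiltonian improve this to a bound that holds with probability tending to one. A linearized cavity equation then contracts, so the formula remains correct beyond $t_0$.

When $\alpha>1$, we expand the bound of Theorem~\ref{t:1rsb} near $x=1$, in the spirit of \cite{Toninelli}.

\section{Non-reconstruction}

\subsection{The linearized recursion}

A \emph{refinement} is a law $\pi$ of a pair $z=(m,M)\in[-1,1]^2$ with $m\sim\nu$ and $\E[M\mid m]=m$. The trivial refinement $\pi^0$ has $M=m$. For $j=1,2$, define the probability measure
\[
(\Rec_j\pi)[g]=\E\bigg[\frac{Z(\bfM)}{Z(\bfm)}\,g\big(\mg(\bfm),\mg(\bfM)\big)\bigg],
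\]
where $\bfm$ and $\bfM$ list the coordinates of $D_j$ independent samples from $\pi$. The same $h$ and $\theta_i$ are used in all four terms. Note that $\Rec_1\pi^0=\pi^0$.

Suppose that $\E[M'\mid m,M]=M$, and let $\pi,\pi'$ be the laws of $(m,M)$ and $(m,M')$. By Taylor's formula, $(\pi'-\pi)[g]=\varrho[g_{MM}]$, where $\varrho$ is the positive measure
\[
\varrho[\psi]=\E\Big[(M'-M)^2\int_0^1(1-r)\,\psi\big(m,M+r(M'-M)\big)\,dr\Big].
\]
We say that $\varrho$ \emph{represents} $\pi'-\pi$. Define a positive operator on $C([-1,1]^2)$ by
\[
(\Lin_\pi\psi)(m_1,M_1)=\kappa\int\E\bigg[\frac{\theta^2(1-M^2)^2\,\psi(m\oplus\theta m_1,M\oplus\theta M_1)}{(1+\theta mm_1)(1+\theta MM_1)^3}\bigg](\Rec_2\pi)(dm,dM).
\]
Singling out one child produces the function $\frac{1+\theta MM_1}{1+\theta mm_1}g(m\oplus\theta m_1,M\oplus\theta M_1)$. Its second derivative in $M_1$ is the expression in brackets with $\psi=g_{MM}$. Therefore, along any segment of refinements $\omega_s=\omega_0+s(\pi'-\pi)$,
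\begin{equation}\label{e:dT}
\frac d{ds}(\Rec_1\omega_s)[g]=\varrho[\Lin_{\omega_s}g_{MM}].
\end{equation}

For finite measures on $[-1,1]^2$, set
\[
B(\varrho,\varrho')=\iint\mathsf k\,d\varrho\,d\varrho',
\qquad
\mathsf k(z_1,z_2)=\E\bigg[\frac{\theta^2}{(1+\theta m_1m_2)(1+\theta M_1M_2)^3}\bigg].
\]
The kernel is bounded above and away from zero. Since $\theta$ is symmetric,
\[
\mathsf k(z_1,z_2)=\sum_{i+j\text{ even}}\binom{j+2}2\E[\theta^{i+j+2}]\,(m_1m_2)^i(M_1M_2)^j,
\]
so $B$ is positive semidefinite. Let
\[
\Pi(x,a,b)=1+xa+xb+ab=(1+xa)\big(1+b(x\oplus a)\big).
\]
Then
\begin{equation}\label{e:sym}
\Lin_\pi[\mathsf k(\cdot,z_2)](z_1)=\kappa\int\E\bigg[\frac{\theta_1^2\theta_2^2(1-M^2)^2}{\Pi(m,\theta_1m_1,\theta_2m_2)\,\Pi(M,\theta_1M_1,\theta_2M_2)^3}\bigg]\,d\Rec_2\pi.
\end{equation}
This is symmetric in $z_1$ and $z_2$. Hence the dual operator $\Lin_\pi^*$ is symmetric for $B$.

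\begin{proposition}\label{p:spectral}
For every refinement $\pi$, there are $\alpha_\pi>0$ and a strictly positive continuous $\psi$ with $\Lin_\pi\psi=\alpha_\pi\psi$. For every positive measure $\varrho$,
\begin{equation}\label{e:rayleigh}
B(\Lin_\pi^*\varrho,\varrho)\le\alpha_\pi B(\varrho,\varrho).
\end{equation}
Moreover, $\alpha_{\pi^0}=\alpha$ and $C^{-1}\alpha^L\le\K^L1\le C\alpha^L$. There is a probability measure $\gamma$ on $\{(x,x):x\in\supp\nu\}$ with $\Lin_{\pi^0}^*\gamma=\alpha\gamma$.
\end{proposition}

\begin{proof}
We have $\Lin_\pi1>0$. By the Schauder--Tychonoff theorem, the map $\gamma\mapsto\Lin_\pi^*\gamma/\gamma[\Lin_\pi1]$ on probability measures has a fixed point $\gamma$. Let $\alpha_\pi$ be its eigenvalue. By the symmetry of \eqref{e:sym}, $\psi=\int\mathsf k(\cdot,z)\gamma(dz)$ is an eigenfunction with the same eigenvalue. Since $\psi$ is bounded above and away from zero, $\Lin_\pi^L1$ is comparable to $\alpha_\pi^L$, uniformly in $L$.

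Put $a_j=B((\Lin_\pi^*)^j\varrho,\varrho)$, with $\varrho\neq0$. Symmetry and Cauchy--Schwarz give $a_j^2\le a_0a_{2j}$. Hence $a_1/a_0\le(a_{2^j}/a_0)^{2^{-j}}$, and the right side tends to $\alpha_\pi$. This proves \eqref{e:rayleigh}.

The operator $\Lin_{\pi^0}^*$ preserves measures on the diagonal and acts on them as $\K^*$. This gives $\alpha_{\pi^0}=\alpha$ and the bounds on $\K^L1$. For $m$ as in \eqref{e:K} and $x\sim\nu$, the law of $m\oplus\theta x$ is absolutely continuous with respect to $T\nu=\nu$. By continuity, $\K^*$ preserves measures on $\supp\nu$, so we may choose $\gamma$ among them.
\end{proof}

\subsection{Convexity}

\begin{proposition}\label{p:convex}
Assume \textup{(A)} or \textup{(B)}. Let $\pi$ be a refinement, $\pi_s=(1-s)\pi^0+s\pi$, and $\varrho$ a positive measure. Then $H(s)=B(\Lin_{\pi_s}^*\varrho,\varrho)$ is convex on $[0,1]$.
\end{proposition}

\begin{proof}
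Under (A) we have $D_2\le1$, so $\Rec_2\pi_s$ and $H(s)$ are affine in $s$.

Assume (B). To a neighbor with data $(\theta,m,M)$, associate $u=\artanh(\theta m)$ and $v=\artanh(\theta M)$. Let $X=h+\sum u$ and $Y=h+\sum v$, with sums over the $D_2$ neighbors in the definition of $\Rec_2$. Then
\[
\frac{Z(\bfM)}{Z(\bfm)}=\frac{\cosh Y}{\cosh X}\prod\frac{\cosh u}{\cosh v},
\qquad
\Pi(\tanh X,\tanh u_1,\tanh u_2)=\frac{\cosh(X+u_1+u_2)}{\cosh X\cosh u_1\cosh u_2}.
\]
Here the indices $1,2$ refer to the two additional neighbors in \eqref{e:sym}. The powers of $\cosh X$ and $\cosh Y$ cancel there, and the integrand becomes
\[
\sech(X+u_1+u_2)\,\sech^3(Y+v_1+v_2)\prod_{j=1,2}\theta_j^2\cosh u_j\cosh^3v_j\ \prod\frac{\cosh u}{\cosh v}.
\]
The function $\sech$ is the Fourier transform of the probability measure $\varsigma(dk)=dk/(2\cosh(\pi k/2))$, and $\sech^3$ is that of $\varsigma^{*3}$. By independence and the symmetry of $\theta$ and $h$,
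\[
H(s)=\frac1d\iint\E[\cos((k+l)h)]\;S(k,l)^2\;G''\big(\chi_s(k,l)\big)\,\varsigma(dk)\,\varsigma^{*3}(dl),
\]
where
\[
S=\int\E\big[\theta^2\cosh u\cosh^3v\,\cos(ku+lv)\big]\,d\varrho,
\qquad
\chi_s=\int\E\Big[\frac{\cosh u}{\cosh v}\cos(ku+lv)\Big]\,d\pi_s.
\]
Both are real, and $\chi_s$ is affine in $s$. Since $\sech v=\sqrt{1-\theta^2M^2}$ is concave in $M$, Jensen's inequality gives $|\chi_s|\le1$. Thus $H$ is a positive mixture of convex functions.
\end{proof}

\begin{proposition}\label{p:nonrec}
Assume \textup{(A)} or \textup{(B)}. If $t\in(0,1]$ and $t\alpha<1$, then $r_L(t)\to0$.
\end{proposition}

\begin{proof}
Realize all depths on one infinite tree, with a consistent family of cavity magnetizations of law $\nu$, and sample the spins from the corresponding Gibbs measure. Let $m$ be the root magnetization. Let $M_L$ be the conditional mean of $\sigma_o$ given the environment and the spins at depth at least $L$. Then $(m,M_L)$ has the law of $(\varphi(\bfm),\varphi(\tau))$, which we call $\pi^{(L)}$. Decomposing at the root, as in \cite{MM}, gives
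\[
\pi^{(L+1)}=\Rec_1\big((1-t)\pi^0+t\pi^{(L)}\big).
\]
The reverse martingale $M_L$ converges to a limit $M$. The law $\pi$ of $(m,M)$ is a refinement with $\pi=\Rec_1\pi_t$, where $\pi_s=(1-s)\pi^0+s\pi$. We must show that $\pi=\pi^0$.

We first prove that
\begin{equation}\label{e:top}
t\,\alpha_{\pi_t}\le1.
\end{equation}
Let $\varrho_L$ represent $\pi^{(L)}-\pi$, and let $\psi$ be the positive eigenfunction of $\Lin_{\pi_t}$. Apply \eqref{e:dT} with $g_{MM}=\psi$ to get
\[
\varrho_{L+1}[\psi]=\int_0^t\varrho_L\big[\Lin_{\pi_t+s(\pi^{(L)}-\pi)}\psi\big]\,ds=\big(t\alpha_{\pi_t}+o(1)\big)\varrho_L[\psi].
\]
The last step holds because $\Lin_\omega\psi$ depends continuously on $\omega$, from the weak topology to the supremum norm. Since $|M_0|=1$ and $|M|<1$, we have $\varrho_0\ne0$, and the first equality gives $\varrho_L[\psi]>0$ for all $L$. On the other hand, $\varrho_L[\psi]\le C\,\E(M_L-M)^2\to0$. This proves \eqref{e:top}.

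Now let $\varrho$ represent $\pi-\pi^0$. By \eqref{e:dT}, $\varrho=\int_0^t\Lin_{\pi_s}^*\varrho\,ds$. Proposition~\ref{p:convex}, \eqref{e:rayleigh} and \eqref{e:top} give
\[
B(\varrho,\varrho)=\int_0^tH(s)\,ds\le\frac t2\big(H(0)+H(t)\big)\le\frac{t\alpha+1}2\,B(\varrho,\varrho).
\]
Hence $B(\varrho,\varrho)=0$. As $\varrho\ge0$ and $\mathsf k>0$, it follows that $\varrho=0$.
\end{proof}

\section{The interpolation}\label{s:interp}

We use the Franz--Leone interpolation \cite{FL}, with a reservoir of unused half-edges as in \cite{CP}. Let $\ell=N^{9/10}$ and $t\in[0,1]$. Take a Poisson number of vertices with mean $N$, with independent degrees and fields, and discard those of degree greater than $\log N$. Insert a Poisson number of edges with mean $t(dN-\ell)/2$, and a Poisson number of factors $1+a\sigma$, $a\sim\hat\nu$, with mean $(1-t)(dN-\ell)$. Each is placed at uniformly chosen unused half-edges.

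Let $O$ be the set of half-edges that remain unused. We have $|O|=(1+o(1))\ell$ outside an event of probability smaller than any power of $N$, which we ignore. For $i\in O$, let $\sigma_i$ be the spin at the vertex of $i$. The multi-overlaps of independent replicas are
\[
Q_n=\frac1{|O|}\sum_{i\in O}\sigma_i^1\cdots\sigma_i^n.
\]

\subsection{Perturbation}

A \emph{local observable} is a function $U(\sigma)=\ell^{-1}\sum_{i\in O}u_i(\sigma)$, where $u_i$ is a fixed bounded measurable function of the depth-$R$ neighborhood of $i$, with its weights and spins. Given local observables $U_1,\dots,U_p$ and $x\in[0,1]^p$, we add $N^{4/5}\sum_jx_jU_j$ to the Hamiltonian. Let $\la\cdot\ra$ be the resulting Gibbs average, $\mathcal Z$ the partition function, and $f_N(t)=N^{-1}\E\log\mathcal Z$. All error terms in this section are uniform in $x$.

The perturbation changes $f_N$ by $o(1)$. Changing the spins or the graph at a bounded number of vertices changes the perturbation by $O(N^{-1/10}(\log N)^{R+1})$. It therefore contributes only $o(1)$ to every local computation below.

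Adding or moving one vertex, edge or factor changes $\log\mathcal Z$ by $O(\log N)$, under the usual switching coupling. Azuma's inequality and the concentration of the three Poisson counts give $\E|\log\mathcal Z-\E\log\mathcal Z|=O(N^{3/5})$. Since $\log\mathcal Z$ is convex in $x_j$ and $N^{3/5}\ll N^{4/5}$, the standard convexity argument \cite[Section 3.2]{PanBook} shows that
\begin{equation}\label{e:selfav}
\sum_{j=1}^p\E\big\la|U_j-\E\la U_j\ra|\big\ra\longrightarrow0
\end{equation}
after averaging over $x\in[0,1]^p$.

\subsection{The free energy}

Define
\[
\Delta_N(t)=\Psi(\hat\nu)+\frac t2(\nu,\nu)-f_N(t),
\qquad
\Dev_N(t)=\sum_nc_n\E\la(Q_n-q_n)^2\ra.
\]
Let $\Delta(t)=\limsup_N\Delta_N(t)$, which does not depend on the perturbation. At $t=0$ the unperturbed spins are independent, and at $t=1$ the model differs from the original one in $o(N)$ vertices and edges. Hence
\begin{equation}\label{e:ends}
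\Delta_N(0)=o(1),\qquad\Delta_N(1)=\Phi_{\mathrm{RS}}-F_N+o(1).
\end{equation}

\begin{proposition}\label{p:interp}
We have
\begin{equation}\label{e:dDelta}
\Delta_N'(t)=\frac12\sum_n\frac{c_n}n\E\la(Q_n-q_n)^2\ra+o(1).
\end{equation}
In particular, $\Delta$ is nonnegative, nondecreasing and Lipschitz. For $t$ in a compact subset of $(0,1)$,
\begin{equation}\label{e:sqrt}
\limsup_{N\to\infty}\Dev_N(t)\le C\sqrt{\Delta(t)}.
\end{equation}
\end{proposition}

\begin{proof}
Let $i,j$ be uniform in $O$. Differentiating the Poisson weights and expanding the logarithms gives
\[
f_N'(t)=\frac d2\E\log\la1+\theta\sigma_i\sigma_j\ra-d\,\E\log\la1+a\sigma_i\ra+o(1)
=-\frac12\sum_n\frac{c_n}n\E\la Q_n^2-2q_nQ_n\ra+o(1),
\]
which is \eqref{e:dDelta}.

For \eqref{e:sqrt}, let $|s|$ be small and put $s'=-ts/(1-t)$. Multiply each $\theta$ on an edge by $1+s$ and each $a$ in a factor by $1+s'$, leaving the perturbation unchanged. Call the resulting free energy $f_N^s$. Let $\eta_s$ be the law of $(1+s)a$ for $a\sim\hat\nu$. The computation above, applied to an interpolation that replaces the remaining edges by factors with law $\eta_s$, shows that
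\[
\Delta_N^s:=\Psi\big((1-t)\eta_{s'}+t\eta_s\big)+\frac t2\sum_n\frac{c_n}n(1+s)^nq_n^2-f_N^s\ge-o(1).
\]
The second derivative in $s$ of $\log\mathcal Z$ is a variance plus a bounded term for each edge and factor. The other two terms of $\Delta_N^s$ have bounded second derivatives. Thus $\partial_s^2\Delta_N^s\le C$.

At $s=0$, the derivative of the $\Psi$ term vanishes by the choice of $s'$. The Mecke formula for the edges and factors gives
\[
\partial_sf_N^s\big|_{s=0}=-\frac t2\sum_nc_n\E\la Q_n^2\ra+t\sum_nc_nq_n\E\la Q_n\ra+o(1).
\]
Therefore $\partial_s\Delta_N^s|_{s=0}=\frac t2\Dev_N(t)+o(1)$. Evaluating at $-s$ for small $s>0$, we find
\[
-o(1)\le\Delta_N(t)-\frac{st}2\Dev_N(t)+Cs^2.
\]
Let $N\to\infty$ and optimize over $s$.
\end{proof}

\subsection{The cavity step}

\begin{proposition}\label{p:cavity}
Fix $t\in(0,1)$ and $L\ge1$. Take the interpolating graph and an independent tree $\Tr$ of depth $L$. Attach the boundary edges of $\Tr$ to uniformly chosen elements of $O$, and give the root one unused half-edge. Up to isomorphism, the result is within $o(1)$ in total variation of the interpolating graph rooted at a uniform element of $O$.
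\end{proposition}

\begin{proof}
Explore the neighborhood of a uniform element of $O$. With probability $1-o(1)$, the exploration meets no cycle and no other unused half-edge. Its law converges in total variation to that of $\Tr$. Delete the interior vertices with their edges and factors. Given the explored tree and the counts, the remaining graph is again uniformly distributed, and the half-edges exposed by the deletion are uniform among its unused ones. The numbers of edges, factors, and vertices of each degree occurring in the tree have been shifted by $O(1)$. They are independent Poisson variables with means of order $N$, so the shifts cost $o(1)$ in total variation.
\end{proof}

Attaching $\Tr$ reweights the old Gibbs measure by $(1+o(1))W(\sigma_\partial)$. We identify $v\in\partial$ with the half-edge where it is attached, and we may treat these half-edges as independent. Exploring from two roots also shows that the empirical law of the neighborhoods of $O$ converges in probability to the law of $\Tr$.

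\section{The region $\alpha\le1$}

In this section we assume that $\alpha\le1$ and that (A) or (B) holds. Fix $t_0\in(0,1)$ and put $t_1=(1+t_0)/2$. For vectors indexed by $O$, write $u\cdot w=|O|^{-1}\sum_iu_iw_i$ and $\|u\|^2=u\cdot u$. Set
\[
\bar m_i=\la\sigma_i\ra,\qquad\tilde\sigma=\sigma-\bar m,\qquad\tilde Q=\tilde\sigma^1\cdot\tilde\sigma^2,
\]
and let $\nu_N$ be the empirical law of the $\bar m_i$.

We now choose the perturbation. Fix a depth $R$ and a finite grid $\mathcal Y\subset[-1,1]$ containing $0$. For a tree $\Tr$ of depth $R$, let $y_\Tr$ be $\E[\varphi(\bfm)\mid\Tr]$ rounded to $\mathcal Y$. If the depth-$R$ neighborhood of $i\in O$ is a tree $\Tr$, put $y_i=y_\Tr$ and $\varphi_i(\sigma)=\varphi(\sigma_\partial)$. Otherwise put both equal to zero. Our local observables are
\begin{equation}\label{e:obs}
U_*(\sigma)=\frac1\ell\sum_{i\in O}\big(\varphi_i(\sigma)-y_i\big)^2,
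\qquad
U_b(\sigma)=\frac1\ell\sum_{i\in O}\mathbf 1\{y_i=b\}\,\sigma_i\quad(b\in\mathcal Y).
\end{equation}
In the next two propositions, the parameter $x=x_N$ may depend on $N$.

\subsection{A bound with high probability}

\begin{proposition}\label{p:apriori}
For every $\varepsilon>0$, there are $R$, $\mathcal Y$ and $\delta>0$ with the following property. Suppose that $|t-t_0|\le\delta$, that $\limsup_N\Dev_N(t)\le\delta$, and that \eqref{e:selfav} holds for the observables \eqref{e:obs}. Then, with probability tending to one over the graph and the replicas,
\begin{equation}\label{e:apriori}
\|\bar m-y\|\le2\varepsilon,\qquad d_{\mathrm W}(\nu_N,\nu)\le3\varepsilon,\qquad|\tilde Q|\le7\varepsilon,
\end{equation}
where $d_{\mathrm W}$ is the $1$-Wasserstein distance.
\end{proposition}

\begin{proof}
The Efron--Stein inequality, \eqref{e:chain} and Proposition~\ref{p:spectral} give, at $t=t_0$,
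\[
\E\Var\big(\varphi(\bfm)\mid\Tr\big)\le\int_{-1}^1t_0^R(\K^R1)(x)\,dx\le Ct_0^R.
\]
This is endogeny in the sense of \cite{AB}, and it plays the role of the Poincar\'e inequality in \cite{L1}. Using also Proposition~\ref{p:nonrec}, choose $R$ and $\mathcal Y$ so that
\begin{equation}\label{e:choice}
2r_R(t)+2\,\E\big(\varphi(\bfm)-y_\Tr\big)^2\le\varepsilon^2/4
\end{equation}
for $t$ near $t_0$. Here we used that the law of $\Tr$ is continuous in $t$ in total variation.

By Proposition~\ref{p:cavity},
\[
\E\la U_*\ra=\E\frac{\big\la W(\sigma_\partial)(\varphi(\sigma_\partial)-y_\Tr)^2\big\ra}{\la W(\sigma_\partial)\ra}+o(1).
\]
Flipping the signs of boundary couplings preserves the law of $\Tr$. It also preserves $y_\Tr$, since $\nu$ is symmetric. We may therefore replace $\sigma_v$ by $\epsilon_v\sigma_v$, with independent uniform signs. For fixed $\Tr$, the ratio is a bounded continuous function of the Gibbs marginal of $(\epsilon_v\sigma_v)_{v\in\partial}$. The moments of this random marginal are linear combinations of expected products of even multi-overlaps. So, as $\Dev_N\to0$, the marginal converges in law to the product measure whose means are independent with law $\nu$. For that product measure, the expectation above equals $\E(\varphi(\tau)-y_\Tr)^2$, which is at most the left side of \eqref{e:choice}. Thus $\limsup_N\E\la U_*\ra\le\varepsilon^2/2$ if $\delta$ is small. By \eqref{e:selfav}, we have $\|(\varphi_i(\sigma))_i-y\|\le\varepsilon$ with probability tending to one.

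If the neighborhood of $i$ is a tree, then up to $o(1)$, $\varphi_i(\sigma)$ is the conditional mean of $\sigma_i$ given the spins outside its interior. Most pairs $i,j$ have disjoint tree neighborhoods, and for them $\la(\sigma_i-\varphi_i)(\sigma_j-\varphi_j)\ra=o(1)$. Let $w$ be any vector with $|w_i|\le2$ that is independent of $\sigma$ given the graph. A second moment computation shows that $(\sigma_i-\varphi_i)_i\cdot w\to0$ in probability. Hence
\[
|(\sigma-y)\cdot w|\le\varepsilon\|w\|+o(1)\qquad\text{in probability.}
\]
Taking $w=\bar m-y$ and averaging over $\sigma$ gives the first bound in \eqref{e:apriori}. The empirical law of the $y_i$ converges to the law of $y_\Tr$, so the second follows from the first and \eqref{e:choice}. Taking $\sigma=\sigma^1$ and $w=\tilde\sigma^2$ gives the third.
\end{proof}

\subsection{Contraction}

\begin{proposition}\label{p:contract}
There is $\varepsilon>0$, independent of $R$ and $\mathcal Y$, with the following property. Suppose that $0<t\le t_1$, that \eqref{e:selfav} holds for \eqref{e:obs}, and that \eqref{e:apriori} holds with probability tending to one. Then $\Dev_N(t)\to0$.
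\end{proposition}

\begin{proof}
Put $\Gamma_{ij}=\la\tilde\sigma_i\tilde\sigma_j\ra$ and $V=\la\tilde Q^2\ra=|O|^{-2}\sum_{i,j}\Gamma_{ij}^2$. We first show that $\E V\to0$. Below, $C_L$ denotes constants that depend on $L$ but not on $\varepsilon$, $R$ or $\mathcal Y$.

Attach a tree of depth $L$, and let $j$ be uniform in $O$. By Proposition~\ref{p:cavity}, $\E V=\E\Xi^2+o(1)$, where
\[
\Xi=\frac{\la A\tilde\sigma_j\ra}{\la W\ra}-\frac{\la A\ra\la W\tilde\sigma_j\ra}{\la W\ra^2}
\]
is the new covariance of $\sigma_o$ and $\sigma_j$. Expand $A$ and $W$ in the monomials $\tilde\sigma_S=\prod_{v\in S}\tilde\sigma_v$, $S\subset\partial$. The coefficients and $1/W$ are bounded by $C^{|\Tr|}$, so
\begin{equation}\label{e:expand}
\Big|\Xi-\sum_v\partial_v\varphi(\bar m_\partial)\Gamma_{vj}\Big|
\le C^{|\Tr|}\sum_{|S|\ge2}\Big(|\la\tilde\sigma_S\tilde\sigma_j\ra|+|\la\tilde\sigma_S\ra|\sum_v|\Gamma_{vj}|\Big).
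\end{equation}
Average over the choice of half-edges. The mean of $\la\tilde\sigma_S\tilde\sigma_j\ra^2$ is $\la\tilde Q^{|S|+1}\ra$. The mean of $\la\tilde\sigma_S\ra^2\Gamma_{vj}^2$ is at most $4^{|S|}\la|\tilde Q|\ra V$, as one sees by first averaging over an element of $S\setminus\{v\}$. By the last bound in \eqref{e:apriori}, the right side of \eqref{e:expand} has second moment at most $C_L\varepsilon\,\E V+o(1)$.

Next we square the main term. For the diagonal terms, condition on the graph and on the half-edge $v$. The other boundary magnetizations are independent with law $\nu_N$. Replacing this law by $\nu$ and using \eqref{e:chain}, we obtain
\[
\E\sum_v\big(\partial_v\varphi(\bar m_\partial)\big)^2\Gamma_{vj}^2\le(Ct_1^L+C_L\varepsilon)\,\E V+o(1).
\]
For $v\ne v'$, averaging over the other half-edges turns the corresponding term into
\begin{equation}\label{e:offdiag}
\frac1{|O|^2}\sum_{i,i'}g(\bar m_i,\bar m_{i'})\Lambda_{ii'},
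\qquad
\Lambda_{ii'}=\frac1{|O|}\sum_j\Gamma_{ij}\Gamma_{i'j},
\end{equation}
where the supremum and Lipschitz constant of $g$ are at most $C^{|\Tr|}$. We have $|\Lambda_{ii'}|^2\le\Lambda_{ii}\Lambda_{i'i'}$ and $|O|^{-1}\sum_i\Lambda_{ii}=V$. By Cauchy--Schwarz, replacing $\bar m$ by $y$ in \eqref{e:offdiag} costs at most $C^{|\Tr|}\|\bar m-y\|V$. After this replacement, \eqref{e:offdiag} equals
\[
\frac{\ell^2}{|O|^2}\sum_{b,b'\in\mathcal Y}g(b,b')\,\frac1{|O|}\sum_j\la U_b\tilde\sigma_j\ra\la U_{b'}\tilde\sigma_j\ra,
\]
which tends to zero in $L^1$ by \eqref{e:selfav}. Altogether,
\[
\E V\le(Ct_1^L+C_L\varepsilon)\,\E V+o(1).
\]
Choose $L$ large and then $\varepsilon$ small. This gives $\E V\to0$.

It remains to identify the limit of $\nu_N$. Attach a tree of depth one. Since $\E V\to0$, the expansion above shows that the root magnetization is $\varphi(\bar m_\partial)+o(1)$. It also shows that $\bar m_j$ changes by $\la W\tilde\sigma_j\ra/\la W\ra+o(1)$, which tends to zero in mean square. Write $T_t\mu=T((1-t)\nu+t\mu)$. For continuous $g$ and any weakly continuous functional $\Theta$, Proposition~\ref{p:cavity} now gives
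\[
\E\big[\nu_N[g]\,\Theta(\nu_N)\big]=\E\big[(T_t\nu_N)[g]\,\Theta(\nu_N)\big]+o(1).
\]
Take $\Theta(\mu)=\mu[g]-(T_t\mu)[g]$. Then every subsequential limit in law of $\nu_N$ is almost surely a fixed point of $T_t$, and it lies within distance $3\varepsilon$ of $\nu$. If $\varepsilon$ is small, Proposition~\ref{p:isolated} implies that $\nu_N\to\nu$ in probability. Finally,
\[
\la Q_n\ra=q_n(\nu_N),\qquad\la Q_n^2\ra=\frac1{|O|^2}\sum_{i,j}\la\sigma_i\sigma_j\ra^n=q_n(\nu_N)^2+O(n\sqrt V).
\]
Hence $\Dev_N(t)\to0$.
\end{proof}

\section{The region $\alpha>1$}

\begin{proposition}\label{p:unstable}
If $\alpha>1$, then $\limsup_NF_N<\Phi_{\mathrm{RS}}$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{t:1rsb} with pairs drawn from a refinement $\pi$ on $(-1,1)^2$. At $x=1$ the right side equals $\Par(\nu)$, because $Z$ is multi-affine. Its derivative in $x$ there is
\[
I(\pi)=\E\bigg[\Phi\Big(\frac{Z(M_1,\dots,M_D)}{Z(m_1,\dots,m_D)}\Big)\bigg]-\frac d2\,\E\bigg[\Phi\Big(\frac{1+\theta M_1M_2}{1+\theta m_1m_2}\Big)\bigg],
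\qquad\Phi(z)=z\log z.
\]
It suffices to find a refinement for which $I>0$.

Let $\pi_s=(1-s)\pi^0+s\pi$, and let $\varrho$ represent $\pi-\pi^0$. The function $s\mapsto I(\pi_s)$ is smooth and vanishes at zero. Its first derivative also vanishes there: with only one refined neighbor, the two ratios have the same law, since $T\nu=\nu$. For $Y=a_0+a_1M_1+a_2M_2+a_3M_1M_2>0$, direct differentiation gives
\[
\partial_{M_1}^2\partial_{M_2}^2\Phi(Y)=\frac{2(a_0a_3-a_1a_2)^2}{Y^3}.
\]
Apply this to $\Pi(m,\theta_1M_1,\theta_2M_2)$ and to $1+\theta M_1M_2$, and compare with \eqref{e:sym}. We obtain
\[
\frac{d^2}{ds^2}I(\pi_s)\Big|_{s=0}=2d\,\big(B(\Lin_{\pi^0}^*\varrho,\varrho)-B(\varrho,\varrho)\big).
\]
The right side is positive when $\varrho$ is the eigenmeasure $\gamma$ of Proposition~\ref{p:spectral}. It is also weakly continuous and homogeneous in $\varrho$.

Let $w\ge0$ be bounded and vanish near $\pm1$, and take $M=m\pm\epsilon\sqrt{w(m)}$ with a uniform sign. As $\epsilon\to0$, the measure $2\varrho/\epsilon^2$ converges to $w\nu$, placed on the diagonal. Such measures approximate $\gamma$, because $\gamma$ is carried by $\supp\nu$ and $\nu(\{\pm1\})=0$. So the second derivative is positive for some $\pi$, and $I(\pi_s)>0$ for small $s>0$.
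\end{proof}

\section{Conclusion}\label{s:conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Uniqueness is Proposition~\ref{p:unique}, and the case $\alpha>1$ is Proposition~\ref{p:unstable}. Suppose that $\alpha\le1$. By \eqref{e:ends} and \eqref{e:dDelta}, it is enough to prove that $\Delta(1)=0$.

If $t\kappa<1$, the components of two uniform elements of $O$ converge to independent finite trees, whose root magnetizations have law $\nu$. Then $\Dev_N(t)\to0$ in the unperturbed model. Hence $t_0=\sup\{t:\Delta(t)=0\}$ is positive, and $\Delta(t_0)=0$ by continuity.

Suppose that $t_0<1$. Choose $\varepsilon$ from Proposition~\ref{p:contract}, and then $R$, $\mathcal Y$ and $\delta$ from Proposition~\ref{p:apriori}. Perturb the Hamiltonian by the observables \eqref{e:obs}. By \eqref{e:sqrt} and the continuity of $\Delta$, there is $t_2\in(t_0,\min\{t_1,t_0+\delta\})$ such that $\limsup_N\Dev_N(t)\le\delta$ for $t\in[t_0,t_2]$, uniformly in $x$.

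For each such $t$, the two propositions show that $\Dev_N(t)\to0$ along every sequence $x_N$ that satisfies \eqref{e:selfav}. Since \eqref{e:selfav} holds on average over $x$, the average of $\Dev_N(t)$ over $x$ tends to zero. Integrating \eqref{e:dDelta} over $x$ and over $[t_0,t_2]$ gives $\Delta(t_2)=0$, contrary to the definition of $t_0$. Therefore $t_0=1$, and $F_N\to\Phi_{\mathrm{RS}}$.
\end{proof}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Proposition~\ref{p:phases}]
Use the variables $\artanh m$ in \eqref{e:chain}, with $t=1$ and $x=0$. Each edge contributes a derivative $\theta(1-m^2)/(1-\theta^2m^2)$, whose absolute value is at most $|\theta|$. Hence $(\K^L1)(0)\le(\kappa\E\theta^2)^L$, so $\alpha\le\kappa\E\theta^2$ in every field. Also, \eqref{e:K} gives $\alpha\le C\,\E(1-m^2)^2$, where $|\artanh m-\lambda h|\le CD_2$. Thus $\alpha\to0$ as $\lambda\to\infty$. Theorem~\ref{t:main} now yields both claims of replica symmetry.

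Suppose that $\kappa\E\theta^2>1$. Both $F_N$ and $\Phi_{\mathrm{RS}}$ are Lipschitz in $\lambda$, uniformly in $N$. By Theorem~\ref{t:main}, it suffices to show that at $\lambda=0$ every fixed point $\nu$ has $\alpha>1$. For $\nu=\delta_0$ we have $\alpha=\kappa\E\theta^2$, so let $\nu\ne\delta_0$.

Regard $\gamma$ from Proposition~\ref{p:spectral} as a measure on $[-1,1]$ with $\K^*\gamma=\alpha\gamma$. It differs from $\delta_0$, because $\K^*\delta_0$ charges nonzero points. Define a map $\Theta$ from $[-1,1]$ to the Hilbert space $L^2(\mathrm{law}(\theta)\otimes\gamma)$ by
\[
\Theta(x)(\theta,y)=\frac{\theta x}{1+\theta xy}.
\]
For $m$ as in \eqref{e:K}, the two factorizations of $\Pi$ and the equation for $\gamma$ give
\[
\begin{aligned}
\kappa\,\E\big\|\Theta(m\oplus\theta_1x)-\Theta(m\oplus\theta_1x')\big\|^2
&=\kappa\int\E\bigg[\frac{\theta_1^2\theta_2^2(1-m^2)^2(x-x')^2}{\Pi(m,\theta_1x,\theta_2y)^2\,\Pi(m,\theta_1x',\theta_2y)^2}\bigg]\gamma(dy)\\
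&=\alpha\,\|\Theta(x)-\Theta(x')\|^2.
\end{aligned}
\]
Let $\xi=\mg(m_1,\dots,m_{D_1})$, which has law $\nu$. Let $\mathcal F$ be generated by $D_1$, the $\theta_i$ and the $|m_i|$. The Efron--Stein inequality in the signs of the $m_i$ gives
\[
\E\Var\big(\Theta(\xi)\mid\mathcal F\big)\le\frac\alpha4\,\E\|\Theta(\xi)-\Theta(-\xi)\|^2.
\]
In zero field, the sign of $\xi$ is uniform given $\mathcal F$ and $|\xi|$. Therefore
\[
\E\Var\big(\Theta(\xi)\mid\mathcal F\big)=\frac14\E\|\Theta(\xi)-\Theta(-\xi)\|^2+\E\Var\Big(\frac{\Theta(\xi)+\Theta(-\xi)}2\,\Big|\,\mathcal F\Big).
\]
The last term is positive. Indeed, $\Theta(\xi)+\Theta(-\xi)$ determines $|\xi|$ because $\gamma\neq\delta_0$, and $|\xi|$ is not determined by $\mathcal F$ when at least two of the products $\theta_im_i$ are nonzero. Hence $\alpha>1$.
\end{proof}

\end{document}
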